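# When can one hear the commensurability class of an arithmetic manifold?

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the symmetric spaces of noncompact type whose isospectral closed irreducible arithmetic quotients are always commensurable. They are exactly those whose absolute Weyl group contains $-1$. In one direction, we remove Schanuel's conjecture from the isospectral rigidity theorem of Prasad–Rapinchuk and Garibaldi. In the other, we construct arbitrarily large families of isospectral noncommensurable manifolds for every remaining space. These include closed real hyperbolic manifolds of dimensions $5,9,13,\dots$ and closed complex hyperbolic manifolds of every complex dimension at least $2$.

## 1. Introduction

Let $X$ be a symmetric space of noncompact type, with the metric given by the Killing form. We say that $X$ has *type* $\Phi$ if every simple factor of $\operatorname{Lie}(\operatorname{Isom}X)\otimes\mathbb C$ has root system $\Phi$. Every irreducible $X$ has a type, as does every $X$ that admits an irreducible lattice. The Weyl group $W(\Phi)$ contains $-1$ except when
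$$\Phi=A_n\ (n\ge2),\qquad D_{2n+1}\ (n\ge 2),\qquad E_6 .$$

A manifold $M=\Gamma\backslash X$ is *arithmetic, defined by $(k,G)$*, if the following hold:

- $G$ is an absolutely simple adjoint group over a number field $k$.
- For $H=R_{k/\mathbb Q}G$, there is a surjection $H(\mathbb R)^0\to\operatorname{Isom}(X)^0$ with compact kernel.
- The image of $H(\mathbb Z)\cap H(\mathbb R)^0$ is commensurable with $\Gamma$.

Thus "arithmetic" includes "irreducible" and "finite volume". By Margulis's theorem, all irreducible finite-volume quotients are arithmetic when $\operatorname{rank}X\ge2$. Two manifolds are *commensurable* if they have isometric finite covers.

Let $L(M)$ be the set of lengths of closed geodesics in $M$, not necessarily primitive, without multiplicities. Closed locally symmetric manifolds of noncompact type with the same Laplace spectrum on functions have the same set $L(M)$ [PR09, Thm. 10.1].

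### Previous results

The question is whether isospectral arithmetic manifolds must be commensurable.

- Reid [Re] proved that they must be for hyperbolic manifolds of dimensions $2$ and $3$; see also [CHLR].
- Prasad and Rapinchuk [PR09, PR10], completed in type $D_4$ by Garibaldi [Ga], proved the same for absolutely simple real groups with $-1\in W(\Phi)$. They need only $\mathbb Q\cdot L(M_1)=\mathbb Q\cdot L(M_2)$. However, **in rank at least two their theorem assumes Schanuel's conjecture**.
- Bhagwat, Pisolkar and Rajan [BPR] avoided that conjecture by replacing isospectrality with the stronger hypothesis of representation equivalence.
- Lubotzky, Samuels and Vishne [LSV] constructed isospectral noncommensurable quotients of the symmetric spaces of $\mathrm{PGL}_d(\mathbb R)$ and $\mathrm{PGL}_d(\mathbb C)$ for $d\ge3$.
- In the three exceptional families above, [PR09, §9] gives noncommensurable manifolds with the same set $\mathbb Q\cdot L(M)$. Isospectrality was left open; see [PR13, §10].

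To my knowledge, no isospectral noncommensurable examples were known in rank one, or in types $D_{2n+1}$ $(n\geq 2)$ and $E_6$.

### New results

All the following statements are unconditional.

**Theorem A.** *Let $X$ have type $\Phi$ with $-1\notin W(\Phi)$, and put $\mathcal G=\operatorname{Isom}(X)^0$. There are arbitrarily large finite families of torsion-free cocompact arithmetic lattices $\Gamma_j\subset\mathcal G$ such that*

1. *the unitary representations $L^2(\Gamma_j\backslash\mathcal G)$ are isomorphic;*
2. *the manifolds $\Gamma_j\backslash X$ are pairwise noncommensurable.*

*In particular, these manifolds are isospectral on functions and on $p$-forms for all $p$.*

**Theorem B.** *For $i=1,2$, let $M_i=\Gamma_i\backslash X_i$ be arithmetic, defined by $(k_i,G_i)$, and not necessarily compact. Suppose $L(M_1)=L(M_2)$.*

1. *The spaces $X_1$ and $X_2$ are isometric. There is an isomorphism $k_1\cong k_2$ under which $G_1$ and $G_2$ are inner forms of each other.*
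2. *If their common type $\Phi$ satisfies $-1\in W(\Phi)$, then $M_1$ and $M_2$ are commensurable.*
3. *In every type, $M_1$ determines the commensurability class of $M_2$ up to finitely many possibilities.*

Together these theorems answer the question completely.

**Corollary C.** *Let $X$ have type $\Phi$. Isospectral closed arithmetic quotients of $X$ are always commensurable if and only if $-1\in W(\Phi)$.*

**Corollary D.** *Let $n\ge2$. Isospectral noncommensurable closed arithmetic real hyperbolic $n$-manifolds exist if and only if $n\equiv1\pmod 4$. Complex hyperbolic examples exist in every complex dimension $n\geq 2$.*

We do not remove Schanuel's conjecture under the weaker hypothesis $\mathbb Q\cdot L(M_1)=\mathbb Q\cdot L(M_2)$, and we do not treat nonarithmetic manifolds.

### Methods

For Theorem A we use locally isomorphic groups of the kind constructed in [PR09, §9], and we arrange their trace formulas following Langlands and Kottwitz [K86]. The new point is that a Chevalley involution changes local obstructions only by a sign, while a compact real place forces the global obstruction group to be killed by $2$. No endoscopic transfer is needed.

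For Theorem B we adapt the Pila–Zannier strategy. An equality of lengths is a quadratic relation between logarithms of algebraic numbers. Point counting and Ax's theorem show that all but subexponentially many such relations force a multiplicative relation. We then produce exponentially many relations involving generic elements in the sense of [PR03].

## 2. Proof of Theorem A

In this section $-1\notin W(\Phi)$, and $G$ is a quasi-split absolutely simple adjoint group of type $\Phi$ over a number field $k$. Write $\mathbb A$ for the adeles of $k$. For $z\in Z^1(k,G)$, the twisted group $G_z$ has points $G(\bar k)$ and Galois action $\sigma*g=z_\sigma\sigma(g)z_\sigma^{-1}$.

### 2.1. Cohomological facts

Let $I$ be a connected reductive $k$-group. Its algebraic fundamental group $\pi_1(I)$ is the Galois module $X_*(T)/(\text{coroot lattice})$, for any maximal $k$-torus $T$. Put
$$A(I)=\big(\pi_1(I)_{\operatorname{Gal}(\bar k/k)}\big)_{\rm tors}.$$
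We use the following results.

**(C1)** There are canonical maps
$$\alpha_v:H^1(k_v,I)\to\big(\pi_1(I)_{\operatorname{Gal}(\bar k_v/k_v)}\big)_{\rm tors},$$
compatible with isomorphisms and bijective for finite $v$. A family $(x_v)$ of local classes, almost all trivial, comes from $H^1(k,I)$ if and only if $\sum_v\alpha_v(x_v)=0$ in $A(I)$. See [K86, Thm. 1.2, Prop. 2.6], and [Bo] for this formulation.

**(C2)** All nonempty fibres of $H^1(k,I)\to\prod_vH^1(k_v,I)$ have the same finite cardinality $h(I)$ [K84, §4]. If $I$ is adjoint, then $h(I)=1$ [PlR, Thm. 6.22].

**(C3)** The Tamagawa number $\tau(I)$ is unchanged by inner twisting [K84, §5; K88].

### 2.2. One involution inverts every torus

**Lemma 2.1.** *There is a $k$-involution $c$ of $G$ with the following property. For every $z\in Z^1(k,G)$ and every maximal $k$-torus $T\subset G_z$, some $\operatorname{Int}(g)$ with $g\in G(\bar k)$ restricts to a $k$-isomorphism from $T$ onto a $k$-torus $T^*\subset G$ on which $c$ acts by inversion.*

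*Proof.* Fix a Galois-stable pinning with torus $T_0$. Let $w_0$ be the longest Weyl element and $\theta$ the pinned automorphism inducing $-w_0$. It is defined over $k$, because $-w_0$ commutes with diagram automorphisms. The principal $\mathfrak{sl}_2$-triple $(e_+,h,e_-)$ of the pinning is $k$-rational and fixed by $\theta$.

Since $G$ is adjoint, the half-sum $\rho^\vee$ of the positive coroots is a cocharacter of $T_0$. Put
$$c=\operatorname{Int}(\rho^\vee(-1))\circ\theta .$$
This is a $k$-involution with $dc(e_\pm)=-e_\pm$. Hence $-dc$ preserves the Kostant slice $\mathfrak s=e_-+\mathfrak g^{e_+}$. It also preserves all invariant polynomials, since it acts as $w_0$ on $\operatorname{Lie}T_0$. By [Kos], the map $\mathfrak s\to\mathfrak g/\!/G$ is a $k$-isomorphism. Therefore
$$dc(Y)=-Y\qquad\text{for all }Y\in\mathfrak s.$$

Choose a regular semisimple $Y'\in\operatorname{Lie}(T)(k)$. Its invariants are $k$-rational, because the twisting is inner. So $Y=\operatorname{Ad}(g)Y'$ lies in $\mathfrak s(k)$ for some $g\in G(\bar k)$. The centralizer $T^*$ of $Y$ is a maximal $k$-torus. The elements $gz_\sigma\sigma(g)^{-1}$ fix $Y$ and hence lie in $T^*$. It follows that $\operatorname{Int}(g):T\to T^*$ is defined over $k$.

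Finally, $c$ preserves $T^*$. It acts on $T_0$ as $-w_0$, so $-dc$ acts on $\operatorname{Lie}T^*$ as an element of the Weyl group. This element fixes the regular vector $Y$, so it is the identity. ∎

In particular, $c$ acts as $-1$ on $\pi_1(G)$, and $\operatorname{Aut}G=G\rtimes\{1,c\}$.

### 2.3. A trace identity

Let $S$ be a finite set of finite places. Let $z,z'\in Z^1(k,G)$ have local classes satisfying
$$[z']_v=[z]_v\quad(v\notin S),\qquad [z']_v=[c(z)]_v\quad(v\in S).\tag{1}$$
There are then $k_v$-isomorphisms $\varphi_v:G_z\to G_{z'}$ of the form
$$\varphi_v=\operatorname{Int}(b_v)\quad(v\notin S),\qquad \varphi_v=\operatorname{Int}(b_v)\circ c\quad(v\in S),$$
with $b_v\in G(\bar k_v)$. The inner isomorphisms $G_z\to G_{z'}$ form a torsor under a connected group. By Lang's theorem and Hensel's lemma, we may choose $\varphi_v$ integral for almost all $v$. We obtain an isomorphism $\varphi:G_z(\mathbb A)\to G_{z'}(\mathbb A)$.

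Call an element $g$ *neat* if the eigenvalues of $\operatorname{Ad}g$ generate a torsion-free group.

**Proposition 2.2.** *Assume (1), and assume that $G_z(k_{v_0})$ is compact for some real place $v_0$. Let $f=\bigotimes f_v\in C_c^\infty(G_z(\mathbb A))$. Suppose that $f_v(g)=f_v(g^{-1})$ for $v\in S$, and that some factor $f_w$ is supported on neat elements. Put $f'=f\circ\varphi^{-1}$. Then, with Tamagawa measures,*
$$\operatorname{tr}\big(f\mid L^2(G_z(k)\backslash G_z(\mathbb A))\big)=\operatorname{tr}\big(f'\mid L^2(G_{z'}(k)\backslash G_{z'}(\mathbb A))\big).$$

*Proof.* Both groups are compact at $v_0$, hence anisotropic over $k$. Their adelic quotients are compact and their rational elements are semisimple. Only neat elements contribute to either trace formula. The Zariski closure of the group generated by a neat semisimple element $\gamma$ is a torus, so the centralizer $I_\gamma$ is connected and reductive. The first trace is therefore the finite sum
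$$\sum_{[\gamma]}\tau(I_\gamma)\int_{I_\gamma(\mathbb A)\backslash G_z(\mathbb A)}f(g^{-1}\gamma g)\,dg\tag{2}$$
over neat conjugacy classes in $G_z(k)$. The second trace has the same form.

Fix a $G(\bar k)$-conjugacy class $C$ containing a neat element of $G_z(k)$ or of $G_{z'}(k)$. We show that $C$ contributes equally to the two sums.

*Step 1: a base point.* The given element lies in a maximal $k$-torus, which is compact at $v_0$. By Lemma 2.1, $C$ contains an element $\delta\in T^*(k)$, where $T^*\subset G$ is compact at $v_0$ and inverted by $c$. Let $I=Z_G(\delta)$. Then
$$c(\delta)=\delta^{-1},\qquad c(I)=I,\qquad c=-1\text{ on }\pi_1(I).\tag{3}$$
Complex conjugation at $v_0$ acts as $-1$ on $X_*(T^*)$, hence on $\pi_1(I)$. Thus
$$2A(I)=0.\tag{4}$$

*Step 2: the contribution of $C$.* Let $F$ be $k$ or a completion of $k$. Let $D(F,z)$ be the fibre of $H^1(F,I)\to H^1(F,G)$ over $[z]$. If $y=g\delta g^{-1}\in G_z(F)$ with $g\in G(\bar F)$, then
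$$x_\sigma=g^{-1}z_\sigma\sigma(g)\tag{5}$$
is a cocycle with values in $I$. This gives a bijection from the $G_z(F)$-conjugacy classes of such $y$ onto $D(F,z)$. Moreover, $\operatorname{Int}(g)$ identifies the inner twist $I_x$ with the centralizer of $y$ over $F$.

Fix nonzero invariant $k$-rational top-degree forms $\omega_G$ and $\omega_I$. They are invariant under conjugation, so they remain rational on all inner twists. The convergence factors of Tamagawa measure depend only on the Galois module of characters of the group, which inner twisting does not change. Hence there are constants $a_v>0$ such that Tamagawa measure on every global twist $I_x$ is $\prod_v a_v|\omega_I|_v$. The same holds for $G$. Use these local measures on all local twists, and let $O(x_v,f_v)$ be the orbital integral attached to $x_v\in D(k_v,z)$.

By (C2) for $G$, a class $x\in H^1(k,I)$ lies in $D(k,z)$ exactly when $x_v\in D(k_v,z)$ for all $v$. By (C1)–(C3) for $I$, the contribution of $C$ to (2) is
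$$\tau(I)\,h(I)\sum_{(x_v)}\ \prod_vO(x_v,f_v).\tag{6}$$
The sum is over the families $x_v\in D(k_v,z)$, almost all trivial, with $\sum_v\alpha_v(x_v)=0$ in $A(I)$. The same formula, with the same $I$, holds for $z'$ and $f'$.

*Step 3: matching the terms.* Let $y=g\delta g^{-1}\in G_z(k_v)$ have class $x_v$.

Suppose $v\notin S$. Then $b_vz_\sigma=z'_\sigma\sigma(b_v)$. By (5), $\varphi_v(y)$ has class $x'_v:=x_v$, and $O(x'_v,f'_v)=O(x_v,f_v)$.

Suppose $v\in S$. Then $b_vc(z_\sigma)=z'_\sigma\sigma(b_v)$, and (3) gives
$$\varphi_v(y)^{-1}=(b_vc(g))\,\delta\,(b_vc(g))^{-1}.$$
By (5), this element has class $x'_v:=c(x_v)$. The involution $c$ preserves $\omega_G$ and $\omega_I$ up to sign, and $f_v$ is invariant under inversion. So again $O(x'_v,f'_v)=O(x_v,f_v)$.

In both cases $x_v\mapsto x'_v$ is a bijection $D(k_v,z)\to D(k_v,z')$. By (3) and (4),
$$\sum_v\alpha_v(x'_v)=\sum_v\alpha_v(x_v)-2\sum_{v\in S}\alpha_v(x_v)=\sum_v\alpha_v(x_v)\quad\text{in }A(I).$$
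Thus the two sums (6) agree term by term. ∎

### 2.4. A connected neat level

For a $k$-group $J$, write $J_\infty=\prod_{v\mid\infty}J(k_v)$.

**Lemma 2.3.** *Let $J$ be absolutely simple and adjoint, with $J_\infty$ noncompact. There is a compact open subgroup $K=\prod_{v\nmid\infty}K_v$ of the finite adelic group such that some $K_w$ consists of neat elements and $J(\mathbb A)=J(k)J_\infty^0K$.*

*Proof.* Start with any $K=\prod K_v$ for which some $K_w$, with $w\mid p$, acts trivially modulo $p^2$ on a lattice in the Lie algebra. The elements of $K_w$ are then neat.

Let $\tilde J$ be the simply connected cover, and let $N$ be the image of $\tilde J(\mathbb A)$ in $J(\mathbb A)$. Then $N$ contains the commutator subgroup. The group $\tilde J_\infty$ is connected, so strong approximation gives
$$J(k)J^0_\infty K=J(k)NJ_\infty^0K.$$
Hence this set is a normal subgroup $B(K)$ containing $N$. It has finite index, by finiteness of class numbers.

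Adjoint groups satisfy weak approximation [PlR, Thm. 7.8]. We can therefore choose coset representatives for $B(K)$ that are trivial outside a finite set $\Sigma$ of finite places, with $w\notin\Sigma$.

For $v\in\Sigma$, replace $K_v$ by the stabilizer in $J(k_v)$ of a chamber of the Bruhat–Tits building. This stabilizer is compact and open. Call the new product $K'$. Since $\tilde J(k_v)$ is transitive on chambers, $B(K')$ contains $J(k_v)$ for every $v\in\Sigma$. So it contains $B(K)$ and all the coset representatives, and equals $J(\mathbb A)$. ∎

### 2.5. The construction

**The groups.** Suppose $\mathcal G$ has $r$ absolutely simple factors and $s$ complex factors. Choose $k$ with $r+1$ real places and $s$ complex places. Assign the compact form of type $\Phi$ to one real place $v_0$. Assign the factors of $\mathcal G$ to the other archimedean places.

Choose a quadratic extension $E/k$ in which a real place splits exactly when its assigned form is an inner form of the split group. The place $v_0$ does not split, because $-1\notin W(\Phi)$. Let $G$ be the quasi-split adjoint group of type $\Phi$ with splitting field $E$. For each archimedean $v$, choose $\xi_v\in H^1(k_v,G)$ giving the assigned form.

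The group $\pi_1(G)$ is cyclic of order $q=n+1$, $4$ or $3$ in types $A_n$, $D_{2n+1}$ and $E_6$ respectively. In particular $q\ge3$. The nontrivial element of $\operatorname{Gal}(E/k)$ acts on it as $-1$, so $A(G)=\pi_1(G)/2\pi_1(G)$. At a finite place $v$ split in $E$, (C1) identifies $H^1(k_v,G)$ with $\pi_1(G)=\mathbb Z/q$, and $c$ acts as $-1$.

Choose distinct finite places $w_0,\dots,w_t$ split in $E$. For $\epsilon\in\{\pm1\}^t$, prescribe the following local classes:

- $\xi_v$ at each archimedean place $v$;
- $\epsilon_j\in\mathbb Z/q$ at $w_j$, for $1\le j\le t$;
- $a\in\mathbb Z/q$ at $w_0$;
- the trivial class at all other places.

Since $2A(G)=0$, a single choice of $a$ makes the sum in $A(G)$ vanish for every $\epsilon$. By (C1), these classes come from a global cocycle $z^\epsilon$. Put $G_\epsilon=G_{z^\epsilon}$.

**Representation equivalence.** Let $J=G_{(1,\dots,1)}$, and choose $K$ by Lemma 2.3. For each $\epsilon$, condition (1) holds with $S=\{w_j:\epsilon_j=-1\}$. Let $\varphi^\epsilon:J(\mathbb A)\to G_\epsilon(\mathbb A)$ be the resulting isomorphism. Put $K_\epsilon=\varphi^\epsilon(K)$, and use $\varphi^\epsilon$ to identify the archimedean groups.

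Apply Proposition 2.2 to the functions $f_\infty\otimes\mathbf 1_K$. Since $\varphi^\epsilon$ preserves measures, the representations
$$\mathcal H_\epsilon=L^2\big(G_\epsilon(k)\backslash G_\epsilon(\mathbb A)/K_\epsilon\big)$$
of $J_\infty$ have the same character. They decompose discretely with finite multiplicities. By linear independence of characters [JL, Lemma 16.1.1], they are isomorphic.

The dimension of the $J^0_\infty$-invariants in $\mathcal H_\epsilon$ is the number of double cosets $G_\epsilon(k)\backslash G_\epsilon(\mathbb A)/J_\infty^0K_\epsilon$. This number is $1$ for $\epsilon=(1,\dots,1)$, hence for all $\epsilon$. Therefore
$$\mathcal H_\epsilon=L^2(\Gamma_\epsilon\backslash J^0_\infty),\qquad \Gamma_\epsilon=G_\epsilon(k)\cap J_\infty^0K_\epsilon .$$

We have $J_\infty^0=U\times\mathcal G$ with $U$ compact. Each $\Gamma_\epsilon$ projects injectively onto a cocompact arithmetic lattice in $\mathcal G$. It is torsion-free, because its elements are neat. Taking $U$-invariants shows that the representations $L^2(\Gamma_\epsilon\backslash\mathcal G)$ are isomorphic. The Hodge Laplacians are given by the Casimir operator, so the manifolds $M_\epsilon=\Gamma_\epsilon\backslash X$ are isospectral in every degree.

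**Noncommensurability.** Suppose $M_\epsilon$ and $M_\eta$ are commensurable. Then an isometry of $X$ conjugates a finite-index subgroup of $\Gamma_\epsilon$ onto one of $\Gamma_\eta$. It permutes the simple ideals of $\operatorname{Lie}(\mathcal G)\otimes\mathbb C$. So for some embeddings $\sigma,\sigma':k\to\mathbb C$, it gives an isomorphism $G_\epsilon\otimes_\sigma\mathbb C\to G_\eta\otimes_{\sigma'}\mathbb C$ matching those subgroups.

Commensurable Zariski-dense arithmetic subgroups have the same field of definition and isomorphic forms over that field [PR09, Prop. 2.5]. Thus $G_\eta$ is $k$-isomorphic to the base change of $G_\epsilon$ by an automorphism of $k$. For fixed $\epsilon$, this allows at most $[k:\mathbb Q]$ isomorphism classes.

A $k$-isomorphism $G_\eta\to G_{\eta'}$ has the form $\operatorname{Int}(b)$ or $\operatorname{Int}(b)\circ c$. It forces $[z^{\eta'}]$ to equal $[z^\eta]$ or $[c(z^\eta)]$. Since $q\geq3$, this gives $\eta'=\pm\eta$.

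The manifolds $M_\epsilon$ therefore represent at least $2^{t-1}/[k:\mathbb Q]$ commensurability classes. As $k$ is fixed and $t$ is arbitrary, Theorem A follows. ∎

## 3. Proof of Theorem B

Fix $\bar{\mathbb Q}\subset\mathbb C$. "Height" means absolute multiplicative Weil height.

### 3.1. Quadratic relations between logarithms

We use two theorems.

**Counting** ([Pi, Thm. 1.6], extending [PW]). Let $Z\subset\mathbb R^n$ be definable in an o-minimal structure. Let $Z^{\rm alg}$ be the union of its connected semialgebraic subsets of positive dimension. For every $d$ and $\varepsilon>0$, the set $Z\setminus Z^{\rm alg}$ has $O(T^\varepsilon)$ points whose coordinates are algebraic of degree at most $d$ and height at most $T$.

**Functional transcendence** [Ax]. Let $u_1,\dots,u_q$, with $q\geq1$, be analytic functions on an interval that are $\mathbb Q$-linearly independent modulo constants. Then
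$$\operatorname{trdeg}_{\mathbb C}\mathbb C(u_1,\dots,u_q,e^{u_1},\dots,e^{u_q})\ge q+1.$$

**Lemma 3.1.** *Let $Q$ be a quadratic form on $\mathbb R^n$ with bilinear form $B$. Fix $d$ and $\varepsilon>0$. Consider the zeros $u$ of $Q$ for which every $e^{u_j}$ is algebraic of degree at most $d$ and height at most $e^R$. For all but $O(e^{\varepsilon R})$ of them, there is a nonzero $a\in\mathbb Q^n$ with $Q(a)=B(u,a)=0$.*

*Proof.* The set $Z=\{x\in\mathbb R_{>0}^n:Q(\log x)=0\}$ is definable in $\mathbb R_{\exp}$, which is o-minimal [Wi]. By the counting theorem, it suffices to treat $u=\log x$ with $x\in Z^{\rm alg}$.

Curve selection gives a continuous semialgebraic arc $x(t)$ in $Z$, for $0\le t<1$, with $x(0)=x$. We may take it analytic and nonconstant on $(0,1)$. Put $u(t)=\log x(t)$. Let $V$ be the smallest subspace defined over $\mathbb Q$ that contains all the vectors $u(t)-u$. Then $q=\dim V\geq1$.

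After renumbering, the first $q$ coordinates form a coordinate system on $V$. By minimality of $V$, the functions $u_1(t),\dots,u_q(t)$ are $\mathbb Q$-linearly independent modulo constants. Their exponentials are algebraic over $\mathbb C(t)$. By Ax's theorem, $u_1(t),\dots,u_q(t)$ are therefore algebraically independent over $\mathbb C$.

The restriction of $Q$ to $u+V$ is a polynomial in these $q$ coordinates that vanishes along the arc. So it vanishes identically. Any nonzero $a\in V\cap\mathbb Q^n$ has the required properties. ∎

### 3.2. Lengths and generic elements

Let $M=\Gamma\backslash X$ be defined by $(k,G)$. Realize $H=R_{k/\mathbb Q}G$ in its adjoint representation. Choose a finite-index subgroup $\Lambda$ of $H(\mathbb Z)\cap H(\mathbb R)^0$ that maps into $\Gamma$. This map is injective and its image has finite index. The group $\Lambda$ is finitely generated and Zariski dense in $H$.

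Let $\mathfrak a$ be the Lie algebra of a maximal $\mathbb R$-split torus of $H$. Identify it with $\mathbb R^r$ using the simple restricted roots. The Killing form becomes a positive definite quadratic form $Q$ with rational coefficients.

For $\gamma\in H(\mathbb R)$, let $\lambda(\gamma)=(\lambda_j(\gamma))$ be its *Jordan projection*: the logarithm of its hyperbolic part, conjugated into the closed positive chamber. The translation length of a semisimple element $\gamma$ satisfies
$$\ell(\gamma)^2=Q(\lambda(\gamma))=\sum_\alpha(\log|\alpha(\gamma)|)^2,\tag{7}$$
where $\alpha$ runs over the roots of a maximal torus containing $\gamma$. The set $L(M)$ consists of the translation lengths of the nontrivial semisimple elements of $\Gamma$ [PR09, §8].

Let $\gamma\in\Lambda$ be semisimple. Each $e^{\lambda_j(\gamma)}$ is the modulus of an eigenvalue of the integer matrix $\operatorname{Ad}\gamma$. All these eigenvalues have modulus at most $e^{\ell(\gamma)}$. Hence
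$$e^{\lambda_j(\gamma)}\text{ has degree at most }2(\dim H)^2\text{ and height at most }e^{\ell(\gamma)}.\tag{8}$$

An element is *$\mathbb R$-regular* if its Jordan projection lies in the open chamber. Let $F$ be a Galois number field splitting $H$, and let $P$ be a finite set of primes. Call $\gamma\in\Lambda$ *$(F,P)$-generic* if it is regular semisimple and $\mathbb R$-regular, and the torus $T=Z_H(\gamma)^0$ satisfies:

- **(G1)** The image of $\operatorname{Gal}(\bar{\mathbb Q}/F)$ in $\mathrm{GL}(X^*(T))$ is the full Weyl group $W=W(H,T)\cong W(\Phi)^{[k:\mathbb Q]}$.
- **(G2)** $\operatorname{rk}_{\mathbb Q_p}T=\operatorname{rk}_{\mathbb Q_p}H$ for all $p\in P$.

Then (G2) also holds for $p=\infty$. Indeed, $T$ centralizes the hyperbolic part of $\gamma$, so it centralizes, and hence contains, a maximal $\mathbb R$-split torus.

**Lemma 3.2.** *There is $\kappa>0$ such that, for all large $R$, the $(F,P)$-generic elements with $\ell(\gamma)\le R$ have at least $e^{\kappa R}$ distinct Jordan projections.*

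*Proof. Step 1: congruence conditions.* This step follows [PR03]. Identify the conjugacy classes in the Weyl groups of all maximal tori with those for one fixed $F$-split maximal torus.

For each conjugacy class, choose a different prime $p\notin P$ that splits completely in $F$, and an embedding $\bar{\mathbb Q}\to\bar{\mathbb Q}_p$. The group $H$ splits over $\mathbb Q_p$. So it has an unramified maximal $\mathbb Q_p$-torus $T_p$ whose Frobenius lies in the chosen class. For $p\in P$, let $T_p$ be a maximal $\mathbb Q_p$-torus containing a maximal split torus.

For each of these primes, let $\Omega_p\subset H(\mathbb Q_p)$ be the set of regular elements conjugate under $H(\mathbb Q_p)$ into $T_p(\mathbb Q_p)$. It is open, and $1$ lies in its closure. By strong approximation for the simply connected cover, the closure of $\Lambda$ in the finite product $\prod_pH(\mathbb Q_p)$ is open. Hence there are $\gamma_0\in\Lambda$ and a finite-index normal subgroup $\Delta\subset\Lambda$ with $\gamma_0\Delta\subset\prod_p\Omega_p$.

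Every element of $\gamma_0\Delta$ is regular semisimple and satisfies (G2) for $p\in P$. Its Galois image over $F$ is a subgroup of $W$ meeting every conjugacy class. By Jordan's theorem that subgroup is $W$, so (G1) holds. It remains to find many $\mathbb R$-regular elements in this coset.

*Step 2: a matrix coefficient with many values.* Let $n$ be the number of positive restricted roots, counted with multiplicity, and put $\rho=\bigwedge^n\operatorname{Ad}$. An element $g$ is $\mathbb R$-regular exactly when $\rho(g)$ is *proximal*, meaning that it has only one eigenvalue of maximal modulus, counted with multiplicity. The spectral radius of $\rho(g)$ depends only on $\lambda(g)$.

The Zariski-dense group $\Delta$ contains an $\mathbb R$-regular element $a$ [BL, Pr]. Let $\mu$ be the dominant eigenvalue of $\rho(a)$. It is real, and $|\mu|>1$. Its rank-one spectral projector $\Pi$ has entries in $\mathbb Q(\mu)$. Put
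$$\psi(g)=\operatorname{tr}(\Pi\rho(g)).$$
This regular function is nonconstant, since $\psi(a^j)=\mu^j$.

The two-sided $H(\mathbb C)$-translates of $\psi$ span a finite-dimensional space $\mathcal V$. By Zariski density, $\mathcal V$ is spanned by finitely many functions $g\mapsto\psi(b_igb_i')$ with $b_i,b_i'\in\Delta$.

If all functions in $\mathcal V$ agree at $g$ and $g'$, then $g$ and $g'$ act identically on $\mathcal V$ by right translation. The kernel of this action is a proper normal subgroup of $H(\mathbb C)=\prod_{\sigma:k\to\mathbb C}G^\sigma(\mathbb C)$. It is thus a product of some but not all of the factors, and it meets $H(\mathbb Q)=G(k)$ trivially. Therefore
$$g\longmapsto(\psi(b_igb'_i))_i$$
is injective on $\gamma_0\Delta$.

Let $\mathcal B_t$ be the set of elements of $\gamma_0\Delta$ of word length at most $t$ in $\Lambda$. By the Tits alternative, $|\mathcal B_t|$ grows exponentially. Since $b_i\mathcal B_tb'_i\subset \mathcal B_{t+O(1)}$, the injectivity above shows that $|\psi|$ takes at least $e^{\kappa_1t}$ nonzero values on $\mathcal B_t$, for some $\kappa_1>0$ and all large $t$.

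For $g\in \mathcal B_t$, the number $\psi(g)\in\mathbb Q(\mu)$ has bounded denominator, and its conjugates are at most $e^{O(t)}$. Take norms of $\psi(g)$ and of $\psi(g)\pm\psi(g')$. This gives a constant $C_1$ such that, with $\delta_t=e^{-C_1t}$, the nonzero values of $|\psi|$ on $\mathcal B_t$ are at least $3\delta_t$, and distinct values differ by at least $3\delta_t$.

*Step 3: making the elements proximal.* For some $\eta>0$, uniformly in $g\in\mathcal B_t$,
$$\mu^{-j}\rho(a^jg)=\Pi\rho(g)+O(e^{-\eta j+O(t)}).$$
The characteristic polynomial of $\Pi\rho(g)$ is $x^{D-1}(x-\psi(g))$, where $D=\dim\rho$. Suppose $\psi(g)\ne0$. On the circles of radius $\delta_t$ about $0$ and $\psi(g)$, this polynomial has modulus at least $\delta_t^D$. On the same circles, the two characteristic polynomials differ by at most $e^{-\eta j+O(t)}$.

Take $j=C_2t$, with $C_2$ a sufficiently large fixed integer. By Rouché's theorem, $\mu^{-j}\rho(a^jg)$ has one eigenvalue within $\delta_t$ of $\psi(g)$, and all its other eigenvalues are within $\delta_t$ of $0$. Thus $a^jg\in\gamma_0\Delta$ is $\mathbb R$-regular, and so it is $(F,P)$-generic.

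Distinct values of $|\psi(g)|$ give distinct spectral radii, hence distinct Jordan projections. Finally, $a^jg$ has word length $O(t)$, so $\ell(a^jg)=O(t)$. ∎

### 3.3. From lengths to tori

Now assume $L(M_1)=L(M_2)$, and use the notation above with subscripts. Choose $m\geq 1$ such that $\gamma^m\in\Lambda_i$ for all $\gamma\in\Gamma_i$ and $i=1,2$. Let $F$ be a Galois number field splitting both $H_i$. Let $P$ be any finite set of primes such that each $G_i$ is quasi-split at all finite places not above $P$.

For $\gamma_i$ in a maximal $\mathbb Q$-torus $T_i\subset H_i$, put $V_i=X^*(T_i)\otimes\mathbb Q$. Evaluation at $\gamma_i$ defines a Galois-equivariant linear map
$$\operatorname{ev}_i:V_i\to\bar{\mathbb Q}^\times\otimes\mathbb Q .$$
There is a decomposition
$$V_i=\bigoplus_{\sigma:k_i\to\bar{\mathbb Q}}V_{i,\sigma}\tag{9}$$
into absolutely irreducible, pairwise nonisomorphic modules for $W_i=W(H_i,T_i)$. The Galois group permutes the summands as it permutes the embeddings $\sigma$.

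**Lemma 3.3.** *There are an $(F,P)$-generic $\gamma_1\in\Lambda_1$, a semisimple $\gamma_2\in\Lambda_2$, and maximal $\mathbb Q$-tori $T_i\ni\gamma_i$ such that*
$$\ell(\gamma_2)=m\,\ell(\gamma_1),\qquad \operatorname{ev}_1\text{ is injective},\qquad \operatorname{im}\operatorname{ev}_1\subset\operatorname{im}\operatorname{ev}_2 .$$

*Proof.* Let $\gamma_1$ be generic. By (G1) and (9), $V_1$ is an irreducible $\operatorname{Gal}(\bar{\mathbb Q}/\mathbb Q)$-module. Since $\gamma_1$ has infinite order, $\operatorname{ev}_1$ is nonzero, and hence injective.

Since $\ell(\gamma_1)\in L(M_2)$, there is a semisimple $\gamma_2\in\Lambda_2$ with $\ell(\gamma_2)=m\ell(\gamma_1)$. The point $(\lambda(\gamma_1),\lambda(\gamma_2))$ is a zero of the rational quadratic form $m^2Q_1\oplus(-Q_2)$.

By Lemma 3.2, the generic elements with $\ell(\gamma_1)\le R$ give at least $e^{\kappa R}$ distinct zeros. By (8), the exponentials of their coordinates have bounded degree and height at most $e^{mR}$. Apply Lemma 3.1 with $\varepsilon<\kappa/m$ and $R$ large. For some pair $(\gamma_1,\gamma_2)$, we obtain a nonzero rational vector $(a,b)$ with
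$$m^2Q_1(a)=Q_2(b),\qquad m^2B_1(\lambda(\gamma_1),a)=B_2(\lambda(\gamma_2),b).$$
Here $B_i$ is the bilinear form of $Q_i$. Positive definiteness gives $a\ne0$. Clearing denominators, we obtain
$$\sum_jn_j\lambda_j(\gamma_1)=\sum_jn'_j\lambda_j(\gamma_2)\tag{10}$$
with integer coefficients and the $n_j$ not all zero.

The torus $T_1$ contains a maximal $\mathbb R$-split torus. Choose roots $\alpha_j$ of $T_1$ that restrict to the simple restricted roots for the chamber determined by $\gamma_1$. The characters $\alpha_j+\bar\alpha_j$ are linearly independent, and their values at $\gamma_1$ are $e^{2\lambda_j(\gamma_1)}$. Each $e^{2\lambda_j(\gamma_2)}$ is a product of two eigenvalues of $\operatorname{Ad}\gamma_2$, so it is a character value of any maximal $\mathbb Q$-torus $T_2\ni\gamma_2$.

Thus (10) gives $\chi_1(\gamma_1)=\chi_2(\gamma_2)$ for characters $\chi_i$ of $T_i$ with $\chi_1\ne0$. The images of $\operatorname{ev}_1$ and $\operatorname{ev}_2$ therefore meet nontrivially. Both are Galois-stable and the first is irreducible, so it is contained in the second. ∎

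**Proposition 3.4.** *One can identify $k_1$ and $k_2$ with one field $k$ and find maximal $k$-tori $S_i\subset G_i$ such that*

1. *some $\bar k$-isomorphism $G_1\to G_2$ restricts to a $k$-isomorphism $S_1\to S_2$;*
2. *for every place $v$ above $P\cup\{\infty\}$, each $S_i$ contains a maximal $k_v$-split torus of $G_i$.*

*Moreover, $\operatorname{rk}_{\mathbb Q_p}H_1=\operatorname{rk}_{\mathbb Q_p}H_2$ for every prime $p$.*

*Proof.* Take $\gamma_i$ and $T_i$ from Lemma 3.3. Below, "by symmetry" refers to the same argument with $M_1$ and $M_2$ exchanged.

*Ranks.* The lemma gives $\dim T_1\le\dim T_2$. By symmetry, $H_1$ and $H_2$ have equal absolute rank. So $\operatorname{ev}_2$ is injective too, and there is a Galois-equivariant isomorphism
$$\vartheta:V_1\to V_2,\qquad \operatorname{ev}_2\circ\,\vartheta=m\cdot\operatorname{ev}_1.$$
For $p\in P\cup\{\infty\}$, it follows that
$$\operatorname{rk}_{\mathbb Q_p}H_1=\operatorname{rk}_{\mathbb Q_p}T_1=\operatorname{rk}_{\mathbb Q_p}T_2\le\operatorname{rk}_{\mathbb Q_p}H_2 .$$
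By symmetry, equality holds. Write $T_i=R_{k_i/\mathbb Q}S_i$. The $\mathbb Q_p$-rank of a restriction of scalars is the sum of the ranks at the places above $p$, so statement 2 follows. Since $P$ may be chosen to contain any given prime, the last assertion follows too.

*Fields.* By (G1), and because $H_2$ splits over $F$, we have $\vartheta W_1\vartheta^{-1}\subset W_2$. By symmetry $|W_1|=|W_2|$, so equality holds. Hence $\vartheta$ matches the summands in (9). This gives an isomorphism of Galois sets $\operatorname{Hom}(k_1,\bar{\mathbb Q})\cong\operatorname{Hom}(k_2,\bar{\mathbb Q})$. We may therefore identify $k_1=k_2=k$ so that $\vartheta(V_{1,\sigma})=V_{2,\sigma}$ for all $\sigma$.

*The map $\vartheta$ is an isometry.* Give $V_i$ the form dual to the Killing form. On each summand a Weyl-invariant form is unique up to scale, so $\vartheta$ is a similarity there. The Galois group acts by isometries and permutes the summands transitively, so the ratio is independent of $\sigma$.

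By (7), the linear form $u_i:\chi\mapsto\log|\chi(\gamma_i)|$ has norm $\ell(\gamma_i)$. Since $u_2\circ\vartheta=mu_1$ and $\ell(\gamma_2)=m\ell(\gamma_1)\ne0$, the ratio is $1$.

*Roots.* Fix one embedding $\sigma$. We obtain a $\operatorname{Gal}(\bar k/k)$-equivariant isometry
$$X^*(S_1)\otimes\mathbb Q\to X^*(S_2)\otimes\mathbb Q$$
that matches the Weyl groups. It matches their reflections, and hence their root lines. So the two types are equal, or they are $B_n$ and $C_n$ with $n\ge3$.

In the latter case, the coordinate lines must correspond, since they form the only Weyl orbit of $n$ root lines. The standard coordinate vectors have squared lengths $1/(4n-2)$ in $B_n$ and $1/(4n+4)$ in $C_n$. As $\vartheta$ is rational, $(2n-1)(2n+2)$ would be a square. But this integer lies strictly between $(2n)^2$ and $(2n+1)^2$. So the types are equal.

For a root $\alpha$, write $\vartheta(\alpha)=q\beta$ with $\beta$ a root and $q\in\mathbb Q$. Then $q^2\in\{1,2^{\pm1},3^{\pm1}\}$, so $q=\pm1$. Thus $\vartheta$ is a Galois-equivariant isomorphism of root systems. The groups are adjoint, so it induces a $k$-isomorphism $S_1\cong S_2$. By the isomorphism theorem for reductive groups, this extends to a $\bar k$-isomorphism $G_1\cong G_2$. ∎

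### 3.4. Conclusion

**Part 1.** By Proposition 3.4(1), the Galois actions on the two Dynkin diagrams agree. So $G_1$ and $G_2$ have the same quasi-split inner form $G^*$.

At every place above $P\cup\{\infty\}$, they have the same Tits index. Indeed, the index is determined by the Galois action on the roots of a maximal torus containing a maximal split torus. At all other places, both groups are quasi-split. A real adjoint simple group is determined by its index. Hence $H_1(\mathbb R)\cong H_2(\mathbb R)$, and $X_1$ and $X_2$ are isometric.

**Part 2.** It suffices to prove $G_1\cong G_2$ over $k$. Such an isomorphism induces an isometry $X_1\to X_2$ and carries $\Lambda_1$ to a group commensurable with $\Lambda_2$.

Suppose the type is $A_1$, $B_n$, $C_n$, $G_2$, $F_4$, $E_7$ or $E_8$. Then $G^*$ is split, $\operatorname{Aut}G^*=G^*$, and $|\pi_1(G^*)|\le2$. By (C1), there is at most one nonsplit form at each finite place. The equality of indices thus gives $G_1\cong G_2$ over every $k_v$. By (C2), $G_1\cong G_2$ over $k$.

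The remaining types are $D_{2n}$ with $n\ge2$. Here we use the following theorem of Garibaldi [Ga, §4].

> Let $G_1,G_2$ be adjoint groups of type $D_{2n}$, $n\geq2$, over a global field $k$, with the same quasi-split inner form. Let $S_i\subset G_i$ be maximal $k$-tori. Suppose that some isomorphism $G_1\to G_2$ over a separable closure restricts to a $k$-isomorphism $S_1\to S_2$. Suppose also that there is a finite set of places outside which both groups are quasi-split, and at which each $S_i$ contains a maximal $k_v$-split torus of $G_i$. Then $G_1\cong G_2$ over $k$.

Proposition 3.4 and the choice of $P$ supply exactly these hypotheses.

**Part 3.** An inner form of $G^*$ has $k_v$-rank at most that of $G^*$, with equality exactly when it is quasi-split over $k_v$. By the last assertion of Proposition 3.4, if $G_1$ is quasi-split at all places above $p$, then so is $G_2$.

A class in $H^1(k_v,G^*)$ whose twist is quasi-split is trivial. So $G_2$ is given by a class in $H^1(k,G^*)$ that is locally trivial outside a finite set depending only on $G_1$. The local cohomology sets are finite, so by (C2) there are only finitely many such classes. Each determines one commensurability class. This proves Theorem B. ∎

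Corollary C follows from Theorems A and B and [PR09, Thm. 10.1]. For Corollary D, real hyperbolic $n$-space has type $A_1$ for $n=2,3$, type $B_{n/2}$ for even $n\ge4$, and type $D_{(n+1)/2}$ for odd $n\ge5$, where $D_3=A_3$. Complex hyperbolic $n$-space has type $A_n$.
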